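\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs,geometry,hyperref}
\usepackage[parfill]{parskip}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\e}{\mathfrak e}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsu}{\mathfrak{su}}
\newcommand{\fsp}{\mathfrak{sp}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tol}{Tol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
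\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\title[Flat bundles with Anosov holonomy]{On the topology of flat bundles with Anosov holonomy over closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which flat $G$-bundles over a closed surface of genus at least two carry a flat connection with Anosov holonomy, for every absolutely simple adjoint real Lie group $G$ of higher rank other than $\PU(p,q)$. All of them do, unless $G$ is $\SL_3\R$ or $\PSp_4\R$, and we list the exceptions for these two groups. As a consequence, every component of the space of representations into $\PSL_n\R$ contains an Anosov representation if and only if $n\geq4$. Our examples combine a Fuchsian representation with representations that it dominates, such as holonomies of branched hyperbolic structures. The main obstruction for $\PSp_4\R$ is a self-intersection number in a four-dimensional anti-de Sitter manifold.
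\end{abstract}

\maketitle

\section{Introduction}

\subsection{A rule and two exceptions}
Let $S$ be a closed and oriented surface of genus $g\geq2$, and let $G$ be a connected simple Lie group with trivial center. The flat bundle of a representation $\rho\colon\pi_1S\to G$ is classified topologically by an element of $\pi_1G$, which we call the \emph{type} of $\rho$ (Definition~\ref{defn:type}). For $G=\PSL_2\R$ the type is the Euler number. Goldman proved that only two of its $4g-3$ possible values are attained by discrete and faithful representations~\cite{Gol88}.

This article studies the same problem in higher rank, where the role of Fuchsian representations is played by \emph{Anosov} representations (Definition~\ref{defn:anosov}). These are discrete and faithful, and they form an open set~\cite{Lab06,GW12}. Throughout, Anosov means Anosov with respect to some proper parabolic subgroup. We ask which types are attained by Anosov representations. Our main result says that Goldman's restriction disappears in higher rank, with two exceptions.

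\begin{thma}[Theorems~\ref{thm:non-hermitian}, \ref{thm:hermitian}, \ref{thm:sl3} \&~\ref{thm:sp4}]\label{thm:A}
Let $G$ be an absolutely simple, connected, adjoint real Lie group of real rank at least $2$ which is not isomorphic to any $\PU(p,q)$. If $c\in\pi_1G$ is the type of a representation $\pi_1S\to G$, then $c$ is the type of an Anosov representation, except precisely in the following cases:
\begin{enumerate}
\item $G=\SL_3\R$, the genus is odd, and $c$ is non-trivial;
\item $G=\PSp_4\R$, and the representations of type $c$ neither lift to $\Sp_4\R$ nor have extremal Toledo number.
\end{enumerate}
For $G=\PU(p,q)$ with $p,q\geq2$, the type of every representation that lifts to $\SU(p,q)$ is the type of an Anosov representation.
\end{thma}

Theorem~\ref{thm:A} holds in every genus. It covers all split groups of higher rank and all exceptional real groups of higher rank. It also implies that every type is attained by an Anosov representation when $G$ is a complex simple group other than $\PSL_n\C$ (Corollary~\ref{cor:complex}).

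The type is constant on connected components of $\Hom(\pi_1S,G)$, but it does not always separate them. For $\PSL_n\R$ with $n\geq3$, Hitchin showed that there are three components when $n$ is odd and six when $n$ is even~\cite{Hit92}. In this case we can decide component by component.

\begin{thma}[Corollary~\ref{cor:psln} and Theorem~\ref{thm:sl3}]\label{thm:B}
For $n\geq4$, every component of $\Hom(\pi_1S,\PSL_n\R)$ contains an Anosov representation. For $n=3$, exactly one component contains none: the non-Hitchin component whose second Stiefel--Whitney number is $g\bmod2$.
\end{thma}

For $\PSp_4\R\cong\SO_0(2,3)$, the number of exceptions grows with the genus.

\begin{thma}[Theorem~\ref{thm:sp4}]\label{thm:C}
An Anosov representation $\pi_1S\to\PSp_4\R$ lifts to $\Sp_4\R$ or has extremal Toledo number. Exactly $4g-5$ types are attained by representations but not by Anosov representations.
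\end{thma}

\subsection{Earlier work}
The best known Anosov representations in higher rank are Hitchin and maximal representations~\cite{Lab06,BILW05,BIW10}. They fill entire components, but they occupy very special types. Guichard--Wienhard observed that an Anosov representation reduces the structure group of its flat bundle over the unit tangent bundle of $S$, and they used this to tell maximal components apart~\cite{GW10}. We use their observation in Section~\ref{sec:exceptions}, and we use their twisted diagonal representations as building blocks.

The study of non-Hitchin Anosov representations into $\SL_3\R$ was initiated by Barbot, who deformed the sum of a Fuchsian representation and a trivial one~\cite{Bar10}. Theorem~\ref{thm:B} says that all of them lie in the component of $\Hom(\pi_1S,\SL_3\R)$ containing his examples. For triangle reflection groups, the corresponding statement is due to Lee--Lee--Stecker~\cite{LLS}.

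In rank one, the problem is classical for $\PU(2,1)$, where the type is the Toledo number. Goldman--Kapovich--Leeb realized all admissible even integers by convex cocompact representations~\cite{GKL01}. Bronstein realized some non-integral values in large genus~\cite{Bro}.

\subsection{The shape of the arguments}
A Fuchsian representation $j$ composed with a non-trivial morphism $\SL_2\R\to G$ is Anosov, but few types arise in this way. We reach the other types in three steps.
\begin{enumerate}
\item Every non-extremal Euler number is realized by a representation with an equivariant holomorphic or anti-holomorphic map. By the Schwarz lemma, this representation is strictly dominated by $j$. The same holds for Toledo numbers in $\PU(n,1)$.
\item We place $j$, some dominated representations, and a compact twist in commuting subgroups of $G$. The relation of $\pi_1S$ need only hold for the product, which gives control over the type.
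\item We check an inequality on weights which ensures that the dominated factors cannot close the singular value gap opened by $j$.
\end{enumerate}
Domination by Fuchsian representations goes back to Salein~\cite{Sal00}; see also~\cite{GKW15,DT16}. Its relation with the Anosov property was developed by Gu\'eritaud--Guichard--Kassel--Wienhard~\cite{GGKW17}.

Most of our obstructions come from characteristic classes on the unit tangent bundle. One case for $\PSp_4\R$ escapes them. There we let $\pi_1S$ act on an open subset of the four-dimensional anti-de Sitter space, push the surface off itself in the time direction, and apply Wu's formula.

\subsection{What remains to be understood}
Our classification is not complete for $\PU(p,q)$, and we do not treat $\PSL_n\C$. In these groups, some types project to a generator of the center of $\SL_n\C$, where $n=p+q$ in the first case. Every representation of such a type is irreducible, which leaves no room for a commuting Fuchsian factor.

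\begin{question}
For $p,q\geq2$, does every component of $\Hom(\pi_1S,\PU(p,q))$ contain an Anosov representation?
\end{question}

Our obstructions use limit maps, so they say nothing about discrete and faithful representations that are not Anosov.

\begin{question}
Do the exceptional components in Theorems~\ref{thm:B} and~\ref{thm:C} contain discrete and faithful representations?
\end{question}

For representations into $\SO_0(2,2)\subset\SO_0(2,3)$, this is closely related to Benoist's question on irreducible surface groups in products of Lie groups; see~\cite{BFMvL}.

\subsection{Organization of the paper}
Section~\ref{sec:background} fixes the conventions on types and Anosov representations. In Section~\ref{sec:products} we introduce dominated products and give a criterion for them to be Anosov. We apply it to non-Hermitian groups in Section~\ref{sec:non-hermitian} and to Hermitian groups in Section~\ref{sec:hermitian}. The two exceptional groups are treated in Section~\ref{sec:exceptions}.

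\section{Background}\label{sec:background}
We write $\nu=2g-2$ and
\[
\Gamma=\pi_1S=\langle a_1,b_1,\ldots,a_g,b_g:[a_1,b_1]\cdots[a_g,b_g]=1\rangle .
\]
The word length of $\gamma\in\Gamma$ is denoted by $|\gamma|$. Unless stated otherwise, $G$ is a connected adjoint Lie group whose Lie algebra $\g$ is non-compact and absolutely simple.

\subsection{Topological types}
\subsubsection{Definition}
We identify $\pi_1G$ with the center of the universal cover $\widetilde G$.

\begin{defn}\label{defn:type}
The \emph{type} of $\rho\colon\Gamma\to G$ is $[A_1,B_1]\cdots[A_g,B_g]\in\pi_1G$, where $A_i,B_i\in\widetilde G$ are arbitrary lifts of $\rho(a_i),\rho(b_i)$.
\end{defn}

Let $\widehat G$ be the connected subgroup with Lie algebra $\g$ of the simply connected complex group with Lie algebra $\g\otimes\C$. Setting $N=\pi_1\widehat G$, we have an exact sequence
\[
1\longrightarrow N\longrightarrow\pi_1G\longrightarrow Z(\widehat G)\longrightarrow1 .
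\]
We denote the image of $c\in\pi_1G$ in $Z(\widehat G)$ by $\bar c$. A representation lifts to $\widehat G$ if and only if its type belongs to $N$.

\subsubsection{Long subalgebras}
Let $h=\mathrm{diag}(1,-1)\in\fsl_2\R$. We call a subalgebra $\fsl_2\R\subset\g$ \emph{long} if the eigenvalues of $\ad h$ on $\g$ lie in $\{0,\pm1,\pm2\}$ and the eigenvalue $2$ is simple. Equivalently, its complexification is the subalgebra of a long root.

\begin{fact}[{\cite{Pra04,Ada04}}]\label{fact:long}
If $\fsl_2\R\subset\g$ is long, then $\pi_1\SL_2\R\to N$ is surjective. The group $N$ is infinite cyclic if $G$ is Hermitian, and it has order at most $2$ otherwise.
\end{fact}

\subsubsection{Toledo numbers}\label{sec:toledo}
Suppose that $G$ is Hermitian of real rank $r$. Let $\omega$ be the K\"ahler form of its symmetric space, normalized so that the minimal holomorphic sectional curvature is $-1$. The \emph{Toledo number} of $\rho$ is $\frac1{2\pi}\int_Sf^*\omega$, where $f$ is any smooth $\rho$-equivariant map. It depends only on the type and defines a morphism $\Tol\colon\pi_1G\to\R$. The type $c$ of a representation satisfies the Milnor--Wood inequality
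\begin{equation}\label{eq:MW}
|\Tol(c)|\leq r\nu ,
\end{equation}
see~\cite{BIW10}. We say that the Toledo number is \emph{extremal} when equality holds.

Long subalgebras correspond to the factors of maximal polydisks, so $\Tol$ restricts to an isomorphism $N\to2\Z$. In particular, \emph{a type $c$ is determined by $\bar c$ and $\Tol(c)$}.

For $G=\PU(n,1)$, we use $\Tol$ to identify $\pi_1G$ with $\frac2{n+1}\Z$. When $n=1$ this is the Euler number.

\subsection{Anosov representations}
Let $\mathfrak a\subset\g$ be a Cartan subspace with Weyl group $W$ and closed positive chamber $\mathfrak a^+$. Let $\mu\colon G\to\mathfrak a^+$ be the Cartan projection. We take as a definition the characterization of Kapovich--Leeb--Porti~\cite{KLP18} and Bochi--Potrie--Sambarino~\cite{BPS19}.

\begin{defn}\label{defn:anosov}
A representation $\rho\colon\Gamma\to G$ is \emph{Anosov} if there are a simple restricted root $\alpha$ and constants $a,b>0$ such that $\alpha(\mu(\rho(\gamma)))\geq a|\gamma|-b$ for all $\gamma\in\Gamma$. A type is \emph{Anosov} if it is the type of an Anosov representation.
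\end{defn}

\begin{rmk}\label{rmk:symmetries}
The set of Anosov types is invariant under automorphisms of $G$. It is also invariant under inversion, as we see by pre-composing with an orientation-reversing automorphism of $\Gamma$.
\end{rmk}

An Anosov representation is discrete and faithful. It has a continuous equivariant \emph{limit map} from the circle $\partial\Gamma$ to the flag manifold defined by $\alpha$ and its opposite root, and this map sends distinct points to transverse flags. We will need the following instances.

\begin{fact}[{\cite{GW12,GGKW17,BPS19}}]\label{fact:limit}
Let $\rho\colon\Gamma\to G$ be Anosov. All the maps below are continuous and equivariant.
\begin{enumerate}
\item If $G=\SL_3\R$, there are maps $\xi\colon\partial\Gamma\to\mathbb P(\R^3)$ and $\xi^*\colon\partial\Gamma\to\mathbb P((\R^3)^*)$ such that $\xi(y)\subset\ker\xi^*(x)$ if and only if $x=y$.
\item If $G=\PSp_4\R\cong\SO_0(2,3)$, at least one of the following holds.
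\begin{enumerate}
\item There is a map $\xi\colon\partial\Gamma\to\mathbb P(\R^4)$ such that $\xi(x)+\xi(y)$ is a symplectic plane for $x\neq y$.
\item There is a map $\xi$ from $\partial\Gamma$ to the isotropic lines of $\R^{2,3}$ such that $\xi(x)$ and $\xi(y)$ are not orthogonal for $x\neq y$. Moreover, if $|\gamma_k|\to\infty$, then $\|\rho(\gamma_k)\|\to\infty$, and every accumulation point of $\rho(\gamma_k)/\|\rho(\gamma_k)\|$ has kernel $\xi(y)^\perp$ for some $y\in\partial\Gamma$.
\end{enumerate}
\end{enumerate}
\end{fact}

\section{Dominated products}\label{sec:products}
\subsection{Overview}
We first produce rank-one representations with prescribed Toledo numbers, all dominated by the same Fuchsian representation (Section~\ref{sec:blocks}). We then assemble them inside $G$ (Section~\ref{sec:assembling}) and give a sufficient condition for the outcome to be Anosov (Section~\ref{sec:criterion}).

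\subsection{Building blocks}\label{sec:blocks}
Let $\mathbb B^n$ be the unit ball of $\C^n$, with its metric of holomorphic sectional curvature $-1$. We fix a complex structure on $S$ and a Fuchsian representation $j\colon\Gamma\to\SU(1,1)\cong\SL_2\R$ that uniformizes it. The function
\[
t(\gamma)=\tfrac12\,d(0,j(\gamma)0)
\]
grows linearly with $|\gamma|$.

The following is a consequence of the work of Bradlow--Garc\'ia-Prada--Gothen. They show that the relevant moduli space of $\mathrm U(n,1)$-Higgs bundles is non-empty, and that one of the two components of the Higgs field vanishes at a minimum of Hitchin's proper function. The case $n=1$ is due to Hitchin.

\begin{fact}[{\cite{Hit87,BGG03}}]\label{fact:holomorphic}
For every $n\geq1$ and every $\tau\in\frac2{n+1}\Z$ with $|\tau|<\nu$, there are a representation $\sigma\colon\Gamma\to\PU(n,1)$ with Toledo number $\tau$ and a $(j,\sigma)$-equivariant map $f\colon\mathbb B^1\to\mathbb B^n$ that is holomorphic or anti-holomorphic.
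\end{fact}

When $n=1$ and $\tau>0$, the map $f$ is the developing map of a branched hyperbolic structure.

\begin{lem}\label{lem:blocks}
For every $n\geq1$ and every $\tau\in\frac2{n+1}\Z$ with $|\tau|\leq\nu$, there is a representation $\sigma_{n,\tau}\colon\Gamma\to\PU(n,1)$ with Toledo number $\tau$ such that:
\begin{itemize}
\item if $|\tau|=\nu$, then $\frac12d(0,\sigma_{n,\tau}(\gamma)0)=t(\gamma)$ for all $\gamma$;
\item if $|\tau|<\nu$, there is $\kappa<1$ such that $\frac12d(0,\sigma_{n,\tau}(\gamma)0)\leq\kappa\,t(\gamma)$ for all $\gamma$.
\end{itemize}
\end{lem}
\begin{proof}
If $|\tau|=\nu$, we take $j$ or its complex conjugate, followed by the standard inclusion $\SU(1,1)\subset\SU(n,1)$.

Otherwise, take $\sigma$ and $f$ from Fact~\ref{fact:holomorphic} and conjugate so that $f(0)=0$. The Schwarz--Pick lemma gives $\|df\|\leq1$. Equality at one point would force $f$ to be an isometry onto a complex geodesic, and then $|\tau|=\nu$. So the continuous $\Gamma$-invariant function $\|df\|$ is everywhere smaller than $1$. We let $\kappa$ be its maximum.
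\end{proof}

\subsection{Assembling the blocks}\label{sec:assembling}
Consider an injective morphism
\[
\psi\colon\fsu(n_1,1)\oplus\cdots\oplus\fsu(n_s,1)\longrightarrow\g .
\]
We also write $\psi$ for the induced morphism $\prod_i\SU(n_i,1)\to G$. Each factor contains a \emph{standard} subalgebra $\fsu(1,1)\cong\fsl_2\R$, and we denote by $h_i\in\g$ the image of its element $h$. After a conjugation, all the $h_i$ belong to $\mathfrak a$.

We call a tuple $(\tau_1,\ldots,\tau_s)$ \emph{admissible} if $\tau_i\in\frac2{n_i+1}\Z$ and $|\tau_i|\leq\nu$ for all $i$, and if the set
\[
J=\{i:|\tau_i|=\nu\}
\]
is non-empty.

\begin{defn}\label{defn:product}
A representation $\rho\colon\Gamma\to G$ is a \emph{dominated product} for $\psi$ and an admissible tuple $(\tau_1,\ldots,\tau_s)$ if there is a compact subgroup $M\subset G$ centralizing the image of $\psi$ such that, for every $\gamma\in\Gamma$,
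\[
\rho(\gamma)\in\psi(g_1,\ldots,g_s)\,M
\]
for some lifts $g_i\in\SU(n_i,1)$ of $\sigma_{n_i,\tau_i}(\gamma)$.
\end{defn}

It is enough to check this condition on the generators of $\Gamma$. The group $M$ may be disconnected, but most of our examples come from the next lemma.

\begin{lem}\label{lem:assemble}
Let $\m\subset\g$ be a compact semisimple subalgebra, possibly zero, that commutes with the image of $\psi$. Let $\widetilde M$ be the corresponding simply connected group, and let
\[
\widetilde\psi\colon\prod_i\widetilde{\PU}(n_i,1)\times\widetilde M\longrightarrow\widetilde G
\]
be the induced morphism. Let $(\tau_1,\ldots,\tau_s)$ be admissible and let $z\in Z(\widetilde M)$. If $c=\widetilde\psi(\tau_1,\ldots,\tau_s,z)$ is central in $\widetilde G$, then $c$ is the type of a dominated product.
\end{lem}
\begin{proof}
Lift the images of the generators under $\sigma_{n_i,\tau_i}$ to $\widetilde{\PU}(n_i,1)$. Their product of commutators is the central element $\tau_i$. By Got\^o's theorem~\cite{Got49}, every element of $\widetilde M$ is a commutator, so some $2g$-tuple in $\widetilde M$ has product of commutators $z$. Applying $\widetilde\psi$, we obtain a $2g$-tuple in $\widetilde G$ with product of commutators $c$. Its projection to $G$ defines the desired representation.
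\end{proof}

Note that $\widetilde\psi(\tau_i)\in N$ whenever $\tau_i\in2\Z$, because $\psi$ integrates to a morphism $\SU(n_i,1)\to\widehat G$.

The following tuples will provide our disconnected twists.

\begin{lem}\label{lem:D}
For every even $k\geq2$, there is a tuple $D_k=(A_1,B_1,\ldots,A_g,B_g)$ in $\OO(k)$ whose product of commutators is $-I$, such that $\det A_1=-1$ and all the other entries have determinant $1$.
\end{lem}
\begin{proof}
Let $A_1$ be a reflection. If $k=2$, let $B_1$ be a rotation of angle $\pi/2$. If $k\geq4$, use Got\^o's theorem to write $-I=[A_2,B_2]$ in $\SO(k)$. In both cases, set the remaining entries equal to $I$.
\end{proof}

\subsection{A criterion on weights}\label{sec:criterion}
Let $V$ be a non-trivial finite-dimensional representation of $\g$, and let $h_J=\sum_{i\in J}h_i$. We say that a weight $\lambda$ of $\mathfrak a$ on $V$ is a \emph{top weight} if $\lambda(h_J)$ is the largest eigenvalue of $h_J$ on $V$.

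\begin{prop}\label{prop:criterion}
Suppose that, for every top weight $\lambda$ and every weight $\lambda'$ that is not a top weight,
\begin{equation}\label{eq:criterion}
\sum_{i\notin J}|\lambda(h_i)-\lambda'(h_i)|\leq\lambda(h_J)-\lambda'(h_J).
\end{equation}
Then every dominated product $\rho$ for $\psi$ and $(\tau_1,\ldots,\tau_s)$ is Anosov.
\end{prop}
\begin{proof}
Let $t_i(\gamma)=\frac12d(0,\sigma_{n_i,\tau_i}(\gamma)0)$ and $X_\gamma=\sum_it_i(\gamma)h_i$. By the Cartan decomposition of the groups $\SU(n_i,1)$, we have $\rho(\gamma)=k\exp(X_\gamma)k'$ with $k,k'$ in a fixed compact subset of $G$. So $\mu(\rho(\gamma))$ stays within bounded distance of the element of $WX_\gamma$ that lies in $\mathfrak a^+$.

By Lemma~\ref{lem:blocks}, we have $t_i=t$ for $i\in J$, and there is $\kappa<1$ such that $0\leq t_i\leq\kappa t$ for $i\notin J$. Weights are integral on $h_J$. Hence~\eqref{eq:criterion} gives
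\begin{equation}\label{eq:gap}
\lambda(X_\gamma)-\lambda'(X_\gamma)\geq(1-\kappa)\,t(\gamma)
\end{equation}
whenever $\lambda$ is a top weight and $\lambda'$ is not.

It remains to convert this gap into a bound for one fixed simple root. Let $d$ be the number of top weights and let $\varpi$ be their sum, both counted with multiplicity. Since $h_J$ acts non-trivially and with zero trace, we have $\varpi(h_J)>0$. Let $\varpi^+\neq0$ be the dominant element of $W\varpi$. Choose a simple root $\alpha$ with $\langle\varpi^+,\alpha^\vee\rangle>0$.

Fix $\gamma$ with $t(\gamma)>0$, and let $w\in W$ be such that $Y=wX_\gamma\in\mathfrak a^+$. By~\eqref{eq:gap}, the value of $w\varpi$ at $Y$ exceeds that of any other sum of $d$ weights by at least $(1-\kappa)t(\gamma)$. Every element of $W\varpi$ is a sum of $d$ weights, and $\varpi^+$ takes the largest value at $Y$ among them. It follows that $w\varpi=\varpi^+$. Comparing with its reflection $s_\alpha\varpi^+\neq\varpi^+$, we get
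\[
\langle\varpi^+,\alpha^\vee\rangle\,\alpha(Y)=\varpi^+(Y)-(s_\alpha\varpi^+)(Y)\geq(1-\kappa)\,t(\gamma).
\]
Since $t(\gamma)$ grows linearly with $|\gamma|$, the representation $\rho$ is Anosov.
\end{proof}

\begin{cor}\label{cor:criterion}
A dominated product is Anosov in each of the following situations.
\begin{enumerate}
\item $J=\{1,\ldots,s\}$.
\item Every weight $\lambda$ of the adjoint representation satisfies
\begin{equation}\label{eq:star}
|\lambda(h_1)|+\cdots+|\lambda(h_s)|\leq2.
\end{equation}
\end{enumerate}
Moreover,~\eqref{eq:star} holds when $s=2$ and both standard subalgebras are long.
\end{cor}
\begin{proof}
In the first situation, the left-hand side of~\eqref{eq:criterion} is zero.

In the second, we take $V=\g$. The largest eigenvalue of $h_J$ is $2$, so top weights vanish on $h_i$ for $i\notin J$. The left-hand side of~\eqref{eq:criterion} is then $\sum_{i\notin J}|\lambda'(h_i)|$, which is at most $2-\lambda'(h_J)$.

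Finally, for a long subalgebra, the eigenspaces of $\ad h_i$ with eigenvalues $\pm2$ lie in the subalgebra itself. They are therefore killed by the other element $h_{i'}$. On all the remaining weight spaces, both $|\lambda(h_1)|$ and $|\lambda(h_2)|$ are at most $1$.
\end{proof}

\section{Non-Hermitian groups}\label{sec:non-hermitian}
\subsection{Overview}
The goal of this section is the following result.

\begin{thm}\label{thm:non-hermitian}
If $G$ is not Hermitian, has real rank at least $2$, and is not $\SL_3\R$, then every element of $\pi_1G$ is an Anosov type.
\end{thm}

The classical Lie algebras concerned are $\fsl_n\R$ for $n\geq4$, $\fso(p,q)$ for $3\leq p\leq q$, $\fsl_n\HH$ for $n\geq3$, and $\fsp(p,q)$ for $2\leq p\leq q$. The exceptional ones are
\[
\g_{2(2)},\ \mathfrak f_{4(4)},\ \e_{6(6)},\ \e_{6(2)},\ \e_{6(-26)},\ \e_{7(7)},\ \e_{7(-5)},\ \e_{8(8)},\ \e_{8(-24)} .
\]
We first deal with the types in $N$ (Section~\ref{sec:liftable}), and then go through the two lists (Sections~\ref{sec:classical} and~\ref{sec:exceptional}). All the branching rules used here and in Section~\ref{sec:hermitian} can be found in~\cite{MP81}.

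\subsection{Liftable types}\label{sec:liftable}
\begin{lem}\label{lem:liftable}
If $G$ is not Hermitian and $\g$ contains two commuting long subalgebras, then every element of $N$ is an Anosov type.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:assemble} with $\m=0$ to the tuples $(\nu,0)$ and $(\nu,2)$. Both resulting types lie in $N$, and they are Anosov by Corollary~\ref{cor:criterion}. By Fact~\ref{fact:long}, they differ by a generator of $N$, which has order at most $2$.
\end{proof}

Lemma~\ref{lem:liftable} applies to $\fsl_n\R$ for $n\geq4$, using two diagonal blocks. It applies to $\fso(p,q)$, using $\fso(2,2)=\fsl_2\R\oplus\fsl_2\R$. It also applies to $\e_{6(6)}$, $\e_{7(7)}$ and $\e_{8(8)}$, using two orthogonal roots.

\subsection{Classical groups}\label{sec:classical}
Our convention is that $\R^{p,q}$ has $p$ positive and $q$ negative directions. We view $\Sym^2j$ as a representation into $\SO_0(2,1)$. We will repeatedly use that $u^2=0$ for every $u\in H^1(S,\Z/2)$.

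\subsubsection{Orthogonal groups}\label{sec:orthogonal}
Let $\g=\fso(p,q)$ with $3\leq p\leq q$. The flat bundle of a representation into $\SO_0(p,q)$ splits as a sum $E_+\oplus E_-$ of a positive and a negative subbundle. Its type is $(w_2(E_+),w_2(E_-))\in(\Z/2)^2$. The subgroup $N=\{(0,0),(1,1)\}$ is covered by Lemma~\ref{lem:liftable}.

Choose characters $\varepsilon_1,\varepsilon_2\colon\Gamma\to\{\pm1\}$ whose classes $u_1,u_2\in H^1(S,\Z/2)$ satisfy $u_1u_2\neq0$. Consider
\[
(\Sym^2j\otimes\varepsilon_1\varepsilon_2)\oplus\varepsilon_1\oplus\varepsilon_2
\]
acting on $\R^{2,1}\oplus\R^{0,1}\oplus\R^{0,1}$. Here $E_+\cong TS\otimes\varepsilon_1\varepsilon_2$ and $E_-\cong\varepsilon_1\varepsilon_2\oplus\varepsilon_1\oplus\varepsilon_2$. Both are orientable, so the image lies in $\SO_0(2,3)$. We compute $w_2(E_+)=0$ and $w_2(E_-)=u_1u_2$. Adding a trivial summand, we obtain a dominated product of type $(0,1)$, which is Anosov by Corollary~\ref{cor:criterion}(1). Exchanging the positive and negative directions gives the type $(1,0)$.

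We are done unless $p$ and $q$ are both even. In that case $G=\SO_0(p,q)/\{\pm I\}$ has four more types. They are the lifts of $-I$ to $\Spin(p)\times\Spin(q)$, namely the pairs of volume elements. Conjugation by a reflection changes the sign of a volume element, so $\OO(p)\times\OO(q)$ permutes these four types transitively. By Remark~\ref{rmk:symmetries}, it suffices to realize one of them.
\begin{itemize}
\item If $p\geq6$, apply Lemma~\ref{lem:assemble} to $\fso(2,2)$ with the tuple $(\nu,1)$, with $\m=\fso(p-2)\oplus\fso(q-2)$, and with $z$ a lift of $-I$. The element $c$ projects to $-I\in\SO_0(p,q)$. The resulting representation is Anosov by Corollary~\ref{cor:criterion}.
\item If $p=4$, write $\R^{4,q}=(\R^{2,1}\otimes\R^2)\oplus\R^{0,q-2}$ and map the generators of $\Gamma$ to the entries of $(\Sym^2j\otimes D_2)\oplus D_{q-2}$. By Lemma~\ref{lem:D}, these matrices lie in $\SO_0(4,q)$ and their product of commutators is $-I$. They define a dominated product into $G$, which is Anosov by Corollary~\ref{cor:criterion}(1).
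\end{itemize}

\subsubsection{Real linear groups}\label{sec:linear}
Let $\g=\fsl_n\R$ with $n\geq4$. If $n$ is odd, then $\pi_1G=N$. If $n=4$, then $\g\cong\fso(3,3)$. So we may assume that $n=2m$ with $m\geq3$. There are two types outside $N$, the volume elements of $\Spin(2m)$, and conjugation by a reflection exchanges them.

Write $\R^{2m}=\R^m\otimes\R^2$. Let one copy of $\fsl_2\R$ act on $\R^m=\Sym^2\R^2\oplus\R^{m-3}$, and let a second copy act on $\R^2$. For the tuple $(\nu,1)$, Lemma~\ref{lem:assemble} gives a dominated product with $\bar c=-I$. On $V=\R^{2m}$, the weights take the values $(2,\pm1)$, $(0,\pm1)$ and $(-2,\pm1)$ on $(h_1,h_2)$. So~\eqref{eq:criterion} holds.

\subsubsection{Quaternionic groups}
The groups $\widehat G=\SL_n\HH$ and $\widehat G=\Sp(p,q)$ are simply connected with center $\{\pm I\}$. They contain the group $\Sp(1)$ of scalar matrices, which contains $-I$. This group commutes with the real matrices, among which we can find a subalgebra $\fsl_2\R$. Lemma~\ref{lem:assemble} with $s=1$, $\tau_1=\nu$ and $z=\pm I$ gives both types. They are Anosov by Corollary~\ref{cor:criterion}(1).

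\subsection{Exceptional groups}\label{sec:exceptional}
For $\e_{6(-26)}$ the group $\pi_1G$ is trivial, and $j$ composed with any non-trivial morphism $\SL_2\R\to G$ does the job. For $\e_{6(6)}$ and $\e_{8(8)}$ the center of $\widehat G$ is trivial, so Lemma~\ref{lem:liftable} is enough.

\subsubsection{The groups built on the split octonions}
Let $\g$ be one of $\g_{2(2)}$, $\mathfrak f_{4(4)}$, $\e_{6(2)}$, $\e_{7(-5)}$, $\e_{8(-24)}$. Tits' construction (see~\cite{BS03}) provides a subalgebra $\g_{2(2)}\oplus\m\subset\g$, where $\m$ is respectively $0$, $\fso(3)$, $\fsu(3)$, $\fsp(3)$ and the compact form of $\mathfrak f_4$. As a $\g_{2(2)}$-module, the complement of this subalgebra is a sum of copies of the $7$-dimensional representation.

\begin{claim}
The center of $\widetilde M$ contains a preimage of every element of $Z(\widehat G)$.
\end{claim}
\begin{proof}
Only $E_6$ and $E_7$ have a non-trivial center. For $E_6$, the faithful representation $\mathbf{27}$ restricts to $(\mathbf7\otimes\mathbf3)\oplus\overline{\mathbf6}$, on which the center of $\SU(3)$ acts by the scalar cube roots of unity. For $E_7$, the faithful representation $\mathbf{56}$ restricts to $(\mathbf7\otimes\mathbf6)\oplus\mathbf{14}'$, where $\mathbf{14}'\subset\Lambda^3\mathbf6$. The element $-I\in\Sp(3)$ acts on it by $-1$.
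\end{proof}

Let $\psi\colon\fsl_2\R\oplus\fsl_2\R\to\g_{2(2)}$ be given by a short root and the orthogonal long root, in this order. On the adjoint and $7$-dimensional representations of $\g_{2(2)}$, and hence on $\g$, the weights take the following values on $(h_1,h_2)$:
\[
(\pm3,\pm1),\quad(\pm2,0),\quad(\pm1,\pm1),\quad(0,\pm2),\quad(0,0).
\]
The value $(0,2)$ has multiplicity one in $\g$, so the second subalgebra is long in $\g$.

Apply Lemma~\ref{lem:assemble} to the tuples $(\nu,0)$ and $(\nu,2)$ and to the elements $z$ given by the claim. By Fact~\ref{fact:long}, we obtain every element of $\pi_1G$. If $J=\{1,2\}$, the representation is Anosov by Corollary~\ref{cor:criterion}(1). If $J=\{1\}$, the top weights have values $(3,\pm1)$, and~\eqref{eq:criterion} is immediate from the list above.

\subsubsection{The split form of $E_7$}
Here $\pi_1G\cong\Z/4$ and $N$ is the subgroup of order $2$. The two types outside $N$ are inverse to each other, so by Remark~\ref{rmk:symmetries} it suffices to realize one of them.

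We number the simple roots as in Bourbaki. Let the first copy of $\fsl_2\R$ be principal in the subalgebra $\fsl_3\R$ with simple roots $\alpha_1,\alpha_3$. Let the second be diagonal in the three commuting subalgebras of $\alpha_2,\alpha_5,\alpha_7$. The two copies commute, and
\[
h_1=2(\alpha_1+\alpha_3)^\vee,\qquad h_2=\alpha_2^\vee+\alpha_5^\vee+\alpha_7^\vee .
\]
Every simple root is even on $h_2$, while $h_2/2$ is not in the coroot lattice. So the element $-I$ of the second copy of $\SL_2\R$ maps to the non-trivial central element of $\widehat G$. Lemma~\ref{lem:assemble} with the tuple $(\nu,1)$ therefore gives a type outside $N$.

For a root $\lambda$, the Cauchy--Schwarz inequality gives $|\lambda(h_2)|\leq\sqrt{12}$, hence $|\lambda(h_2)|\leq2$ by parity. The only top weight of $\g$ is $\alpha_1+\alpha_3$, with values $(4,0)$. Every other weight satisfies $\lambda(h_1)\leq2$. So~\eqref{eq:criterion} holds, and the proof of Theorem~\ref{thm:non-hermitian} is complete.\qed

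\begin{cor}\label{cor:psln}
For $n\geq4$, every component of $\Hom(\Gamma,\PSL_n\R)$ contains an Anosov representation.
\end{cor}
\begin{proof}
By~\cite{Hit92}, there is exactly one non-Hitchin component of each type. Hitchin representations lift to $\SL_n\R$, and they are Anosov and irreducible~\cite{Lab06}. The representations given by Lemma~\ref{lem:liftable} are reducible, and those with type outside $N$ do not lift. So none of the representations constructed above is Hitchin.
\end{proof}

\section{Hermitian groups}\label{sec:hermitian}
\subsection{Overview}
In this section, $G$ is Hermitian of real rank $r\geq2$. We prove the following converse to the Milnor--Wood inequality.

\begin{thm}\label{thm:hermitian}
Let $c\in\pi_1G$ satisfy $|\Tol(c)|\leq r\nu$. If $G=\PU(p,q)$, assume that $c\in N$. If $G=\PSp_4\R$, assume that $c\in N$ or $|\Tol(c)|=2\nu$. Then $c$ is an Anosov type.
\end{thm}

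By Remark~\ref{rmk:symmetries}, we may and will assume that $\Tol(c)\geq0$. Recall that $\fso(2,3)\cong\fsp_4\R$, $\fso(2,4)\cong\fsu(2,2)$ and $\fso^*(8)\cong\fso(2,6)$. One construction handles all cases (Section~\ref{sec:polydisks}), except for the types of $\PSp_{2r}\R$ outside $N$ (Section~\ref{sec:symplectic}).

We will compute Toledo numbers as follows. In the setting of Definition~\ref{defn:product}, the product $\prod_i\mathbb B^{n_i}$ embeds equivariantly in the symmetric space of $G$, with image fixed pointwise by $M$. By invariance, $\omega$ pulls back to a linear combination $\sum_ik_i\omega_i$ of the K\"ahler forms of the factors. A dominated product therefore has Toledo number $\sum_ik_i\tau_i$. If the $i$th standard subalgebra is long, then $k_i=\pm1$. We arrange that $k_i=1$ by pre-composing with complex conjugation on that factor.

\subsection{Enlarged polydisks}\label{sec:polydisks}
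\begin{lem}\label{lem:polydisk}
Let $c\in\pi_1G$, and assume that $c\in N$ if $\g$ is $\fsu(p,q)$ or $\fsp_{2r}\R$. Then $\g$ contains a subalgebra
\[
(\fsl_2\R)^{r-1}\oplus\fsu(n,1)\oplus\m ,
\]
with $\m$ compact and semisimple, such that:
\begin{enumerate}
\item the $r$ standard subalgebras are long and satisfy~\eqref{eq:star};
\item $\bar c$ lies in the image of $Z(\SU(n,1))\times Z(\widetilde M)$.
\end{enumerate}
\end{lem}
\begin{proof}
We treat each family in turn.

\emph{The algebras $\fsu(p,q)$ and $\fsp_{2r}\R$.} We take the block-diagonal subalgebra $(\fsl_2\R)^r$, with $n=1$ and $\m=0$. The weights of the defining representation satisfy $\sum_i|\lambda(h_i)|\leq1$, which gives~\eqref{eq:star}. Condition (2) holds because $\bar c=1$.

\emph{The algebras $\fso(2,q)$ with $q\geq5$.} We take $\fso(2,2)\oplus\fso(q-2)$, with $n=1$. Condition (1) follows from Corollary~\ref{cor:criterion}. The element $-1$ of the spin group lies in the center of $\Spin(q-2)$. When $q$ is even, the center of $\widehat G$ also contains the two volume elements. They are, up to sign, the product of a volume element of $\Spin_0(2,2)=\SL_2\R\times\SL_2\R$ and a volume element of $\Spin(q-2)$. The former can be taken to be $(I,-I)$, which gives (2).

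\emph{The algebras $\fso^*(2k)$ with $k\geq5$.} Here $r=\lfloor k/2\rfloor$. We take $r-1$ diagonal blocks $\fso^*(4)\cong\fsl_2\R\oplus\fsu(2)$ and one last block, equal to $\fso^*(4)$ if $k$ is even and to $\fso^*(6)\cong\fsu(3,1)$ if $k$ is odd. The compact summands form $\m$. On $\C^{2k}$, each $h_i$ acts only in its own block, and its non-zero eigenvalues are $1,1,-1,-1$. Since $\g\otimes\C=\Lambda^2\C^{2k}$, this gives (1).

The center of $\widehat G$ is generated by $-1$ and a product of volume elements of the blocks. In each of the first $r-1$ blocks, one of the two volume elements is the non-trivial central element of $\SU(2)$. The center of the last block contains its own volume elements as well as $-1$. This gives (2).

\emph{The algebra $\e_{6(-14)}$.} We take the symmetric subalgebra $\fsl_2\R\oplus\fsu(5,1)$ from Berger's list~\cite{Ber57}. Its complexification is spanned by a Cartan subalgebra and root spaces, so both standard subalgebras are long and (1) holds. The representation $\mathbf{27}$ restricts to $(\mathbf2\otimes\mathbf6)\oplus\Lambda^4\mathbf6$. The central elements of order $3$ of $\SU(5,1)$ act on it by non-trivial scalars, which gives (2).

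\emph{The algebra $\e_{7(-25)}$.} We start from the symmetric subalgebra $\fsl_2\R\oplus\fso(2,10)$ of~\cite{Ber57} and take $(\fsl_2\R)^3\oplus\fso(8)$ inside it. The three copies of $\fsl_2\R$ are again long. The complement of $\fsl_2\R\oplus\fso(2,10)$ is the tensor product of $\mathbf2$ with a half-spin representation. Its weights satisfy $|\lambda(h_1)|=1$ and $|\lambda(h_2)|+|\lambda(h_3)|=1$. Together with the case of $\fso(2,10)$, this gives~\eqref{eq:star}.

The representation $\mathbf{56}$ restricts to $(\mathbf2\otimes\mathbf{12})\oplus\mathbf{32}$, and one of the volume elements of $\Spin_0(2,10)$ acts on it by $-1$. So (2) also follows from the case of $\fso(2,10)$.
\end{proof}

\begin{prop}\label{prop:polydisk}
Under the assumptions of Lemma~\ref{lem:polydisk}, if $0\leq\Tol(c)\leq r\nu$, then $c$ is an Anosov type.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:polydisk}(2), there are $\tau_0\in\frac2{n+1}\Z$ and $z\in Z(\widetilde M)$ such that $\widetilde\psi(0,\ldots,0,\tau_0,z)$ projects to $\bar c$. Consider an admissible tuple with $\tau_1,\ldots,\tau_{r-1}\in2\Z$ and $\tau_r\in\tau_0+2\Z$. By Lemma~\ref{lem:assemble} and Corollary~\ref{cor:criterion}(2), it yields an Anosov type $c'$ with
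\[
\bar c'=\bar c\qquad\text{and}\qquad\Tol(c')=\tau_1+\cdots+\tau_r .
\]
At least one such tuple exists, and $c$ differs from $c'$ by an element of $N$. Hence $\Tol(c)\in\tau_0+2\Z$.

Now set $\tau_1=\nu$. Since $-\nu\leq\Tol(c)-\nu\leq(r-1)\nu$, we can choose $\tau_2,\ldots,\tau_{r-1}\in\{0,\nu\}$ so that
\[
\tau_r=\Tol(c)-\tau_1-\cdots-\tau_{r-1}
\]
lies in $[-\nu,\nu]$. For this tuple we have $\bar c'=\bar c$ and $\Tol(c')=\Tol(c)$. Therefore $c'=c$ by Section~\ref{sec:toledo}.
\end{proof}

\subsection{Non-liftable symplectic types}\label{sec:symplectic}
It remains to consider $G=\PSp_{2r}\R$ and $\bar c=-I$. Such a type is determined by $\tau=\Tol(c)$. We use direct sums of the tuples in Table~\ref{tab:blocks}, all of which have product of commutators $-I$.

\begin{table}[h]
\centering
\begin{tabular}{clcc}
\toprule
Name & Tuple & Dimension & Toledo number\\
\midrule
$P_e$ & a lift of $\sigma_{1,e}$ to $\SL_2\R$ & $2$ & $e$\\
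$F_\pm$ & (a lift of $\sigma_{1,\pm\nu}$ to $\SL_2\R$) $\otimes\,D_2$ & $4$ & $\pm2\nu$\\
$U$ & $I_2\otimes D_2$ & $4$ & $0$\\
$T_e$ & $P_e\otimes\Sym^2j$ & $6$ & $e$\\
\bottomrule
\end{tabular}
\medskip
\caption{Symplectic blocks. The integer $e$ is odd and $|e|<\nu$. In each tensor product, the first factor is symplectic and the second is orthogonal.}
\label{tab:blocks}
\end{table}

Only the Toledo number of $T_e$ needs a comment. On $\R^2\otimes\R^{2,1}$, the group $\SL_2\R$ acts on three symplectic planes, one of which carries the opposite form. It contributes $(2-1)e$. The group $\SO_0(2,1)$ preserves two transverse Lagrangians and contributes $0$.

The sum of $r$ copies of $P_1$ has Toledo number $r$, so $\tau\equiv r\pmod2$.

\begin{claim}
A direct sum of blocks $P_e$, $F_\pm$ and $U$ that contains at least one block $F_\pm$ is Anosov. So is the direct sum of one block $T_e$ with copies of $U$.
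\end{claim}
\begin{proof}
Both are dominated products, and we check~\eqref{eq:criterion} on $V=\R^{2r}$. In the first case, a top weight equals $1$ on $h_J$ and vanishes on $h_i$ for $i\notin J$. Every other weight satisfies $\lambda'(h_J)\leq0$ and $\sum_{i\notin J}|\lambda'(h_i)|\leq1$. In the second case, list the Fuchsian factor first. The top weights then have values $(2,\pm1)$, and the others have values among $(0,\pm1)$, $(0,0)$ and $(-2,\pm1)$.
\end{proof}

We now realize each $\tau\equiv r\pmod2$ with $0\leq\tau\leq r\nu$. In every case, we add copies of $U$ to reach dimension $2r$.
\begin{itemize}
\item Suppose that $r$ is odd. If $\tau<\nu$, take $T_\tau$. Otherwise, write $\tau=2k\nu+e$ with $1\leq k\leq(r-1)/2$ and $|e|<\nu$, and take $F_+^{\oplus k}\oplus P_e$.
\item Suppose that $r$ is even and $\tau=2k\nu$ with $k\geq1$. Take $F_+^{\oplus k}$. This is the only case required when $r=2$.
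\item Suppose that $r\geq4$ is even and $\tau=0$. Take $F_+\oplus F_-$.
\item Suppose that $r\geq4$ is even and $2\nu$ does not divide $\tau$. Let $k=\max(1,\lfloor\tau/2\nu\rfloor)$, so that $k\leq r/2-1$. The even integer $\tau-2k\nu$ has absolute value at most $2\nu-2$. It is therefore a sum $e+e'$ of odd integers with $|e|,|e'|<\nu$. Take $F_+^{\oplus k}\oplus P_e\oplus P_{e'}$.
\end{itemize}
Together with Proposition~\ref{prop:polydisk}, this proves Theorem~\ref{thm:hermitian}.\qed

\begin{cor}\label{cor:complex}
If $G_\C$ is a complex simple adjoint group other than $\PSL_n\C$, then every element of $\pi_1G_\C$ is the type of an Anosov representation.
\end{cor}
\begin{proof}
The proof of Proposition~\ref{prop:criterion} applies verbatim to $G_\C$. If $\pi_1G_\C$ is trivial, we compose $j$ with any non-trivial morphism $\SL_2\R\to G_\C$.

Otherwise, $G_\C$ has a Hermitian real form $G$ with Lie algebra $\fsp_{2r}\R$ for some $r\geq2$, $\fso(2,q)$ for some $q\geq5$, $\e_{6(-14)}$, or $\e_{7(-25)}$. Since $\widehat G$ contains a compact maximal torus of the complex group, we have $Z(\widehat G)=\pi_1G_\C$. A representation of type $c$ in $G$ has type $\bar c$ in $G_\C$. For every element of $Z(\widehat G)$, we constructed above a dominated product whose type projects to it. Condition~\eqref{eq:criterion} is unchanged when $V$ is complexified, so these representations are Anosov in $G_\C$.
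\end{proof}

\section{The two exceptions}\label{sec:exceptions}
\subsection{Overview}
We now establish the obstructions for $\SL_3\R$ (Section~\ref{sec:sl3}) and for $\PSp_4\R$ (Section~\ref{sec:sp4}). Both start on the unit tangent bundle $p\colon T^1S\to S$ of the hyperbolic structure given by $j$. A unit tangent vector to $\widetilde S$ determines two endpoints $x^+\neq x^-$ in $\partial\Gamma$, and $x^+$ identifies each fiber with $\partial\Gamma$.

The Euler number of $T^1S$ is even, so the Gysin sequence gives the following.

\begin{fact}\label{fact:gysin}
The map $p^*\colon H^2(S,\Z/2)\to H^2(T^1S,\Z/2)$ is injective. A class in $H^1(T^1S,\Z/2)$ that vanishes on the fiber is pulled back from $S$, and hence has square zero.
\end{fact}

\subsection{Curves in the projective plane}\label{sec:sl3}
The type of $\rho\colon\Gamma\to\SL_3\R$ is the second Stiefel--Whitney number $w_2(\rho)$ of its flat vector bundle. The three components of $\Hom(\Gamma,\SL_3\R)$ are the Hitchin component, on which $w_2=0$, and one more component for each value of $w_2$~\cite{Hit92}.

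The representations $\Sym^2j$ and $j\oplus1$ are both Anosov. The first is Hitchin. The second is reducible and satisfies $w_2(j\oplus1)\equiv g-1\pmod2$.

\begin{thm}\label{thm:sl3}
An Anosov representation $\rho\colon\Gamma\to\SL_3\R$ is Hitchin or satisfies $w_2(\rho)\equiv g-1\pmod2$.
\end{thm}
\begin{proof}
Let $E$ be the flat vector bundle of $\rho$, and let $\xi,\xi^*$ be as in Fact~\ref{fact:limit}. The lines $\xi(x^+)$, $\ker\xi^*(x^+)\cap\ker\xi^*(x^-)$ and $\xi(x^-)$ define a splitting
\[
p^*E=L_+\oplus L_0\oplus L_- .
\]
The antipodal map of $T^1S$ is homotopic to the identity and exchanges $L_+$ with $L_-$. So $w_1(L_+)=w_1(L_-)$, and we denote this class by $u_\rho$. Since $E$ is orientable, $L_0$ is trivial and
\[
p^*w_2(E)=u_\rho^2 .
\]

Suppose first that $u_\rho$ is non-zero on the fiber. The same is true of $u_{j\oplus1}$, because the limit curve of $j\oplus1$ is a projective line. By Fact~\ref{fact:gysin}, we get $u_\rho^2+u_{j\oplus1}^2=(u_\rho+u_{j\oplus1})^2=0$, and then $w_2(\rho)=w_2(j\oplus1)$.

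Suppose now that $u_\rho$ vanishes on the fiber. We conclude with a convexity argument in the spirit of~\cite{DGK18,Zim21}. The map $\xi$ lifts to a continuous map $v\colon\partial\Gamma\to\R^3\setminus\{0\}$. The line bundle $\xi^*(x^+)$ is dual to $L_-$, so $\xi^*$ also lifts to a continuous family of linear forms $\varphi_x$. The function $(x,y)\mapsto\varphi_x(v(y))$ does not vanish on the connected set of pairs of distinct points, so we may assume that it is positive there.

For $x\neq x'$, the form $\varphi_x+\varphi_{x'}$ is positive on the compact set $v(\partial\Gamma)$. This set therefore generates a properly convex cone $C$. The cone has non-empty interior. Otherwise the injective map $\xi$ would be a homeomorphism onto a projective line, and it would not lift. Since $\partial\Gamma$ is connected, each $\rho(\gamma)$ maps $C$ to $\pm C$.

So $\Gamma$ preserves a properly convex open subset of $\mathbb P(\R^3)$. As $\rho$ is discrete and faithful and preserves the Hilbert metric, the action is free and proper. The quotient is a surface with fundamental group $\Gamma$, hence a closed convex projective surface. Its holonomy $\rho$ is Hitchin by~\cite{CG93}.
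\end{proof}

\subsection{Circles at the boundary of anti-de Sitter space}\label{sec:sp4}
\begin{thm}\label{thm:sp4}
An Anosov representation $\rho\colon\Gamma\to\PSp_4\R$ lifts to $\Sp_4\R$ or has Toledo number $\pm2\nu$. Consequently, exactly $4g-5$ types of representations $\Gamma\to\PSp_4\R$ are not Anosov.
\end{thm}

We isolate the main step. Suppose that $\rho$ is as in Fact~\ref{fact:limit}(2b). For distinct points $x_1,x_2,x_3$ and non-zero vectors $v_i\in\xi(x_i)$, the Gram determinant
\[
2\langle v_1,v_2\rangle\langle v_2,v_3\rangle\langle v_3,v_1\rangle
\]
is non-zero. Its sign does not depend on the $v_i$, and by connectedness it does not depend on the $x_i$. The span of the three vectors has signature $(2,1)$ if the sign is negative, and signature $(1,2)$ if it is positive.

\begin{prop}\label{prop:ads}
If the signature is $(1,2)$, then the type of $\rho$ is trivial.
\end{prop}
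\begin{proof}
Let $E=E_+\oplus E_-$ be the flat $\R^{2,3}$-bundle of $\rho$, split as in Section~\ref{sec:orthogonal}. We must show that the Euler number of $E_+$ and the class $w_2(E_-)$ both vanish.

Fix $x_0\in\partial\Gamma$ and a Euclidean unit vector $v(x_0)\in\xi(x_0)$. For $y\neq x_0$, let $v(y)\in\xi(y)$ be the Euclidean unit vector with $\langle v(x_0),v(y)\rangle>0$. The sign of the Gram determinant gives
\[
\langle v(x),v(y)\rangle>0\qquad\text{for all }x\neq y .
\]
This property also shows that $v$ is continuous. By connectedness of $\partial\Gamma$, there is a character $\varepsilon\colon\Gamma\to\{\pm1\}$ such that $\rho'=\varepsilon\rho$ preserves the closed convex cone $C$ generated by $v(\partial\Gamma)$. From now on, $\Gamma$ acts through $\rho'$. We set
\[
Q=\{z:\langle z,z\rangle=1\},\qquad\Omega=\{z\in Q:\langle z,v(y)\rangle>0\text{ for all }y\in\partial\Gamma\}.
\]
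Up to the sign of the metric, $Q$ is the four-dimensional anti-de Sitter space. The open invariant subset $\Omega$ is known as the invisible domain; see~\cite{Mes07,BM12,DGK18}. An element of $C\cap Q$ is a positive combination of at least two distinct vectors $v(x)$, so
\begin{equation}\label{eq:hull}
C\cap Q\subset\Omega .
\end{equation}

\begin{claim}
The action of $\Gamma$ on $\Omega$ is free and proper.
\end{claim}
\begin{proof}
A compact subset of $\Omega$ is disjoint from every hyperplane $\xi(y)^\perp$. By Fact~\ref{fact:limit}(2b), its image under $\rho'(\gamma)$ leaves every bounded subset of $\R^{2,3}$ as $|\gamma|\to\infty$. So the action is proper. It is free because $\Gamma$ is torsion-free.
\end{proof}

Let $X=\Omega/\Gamma$, a smooth four-manifold. The set $\{z\in C:\langle z,z\rangle>0\}$ is non-empty and convex, because the bilinear form is non-negative on $C\times C$. Using a partition of unity and normalizing, we obtain a continuous equivariant map
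\[
f_0\colon\widetilde S\to C\cap Q .
\]
We may view $f_0$ as a positive unit section of $E\otimes\varepsilon$, and extend it to a positive subbundle of rank $2$. This subbundle is isomorphic to $E_+\otimes\varepsilon$, which is orientable. It therefore has a unit section $f_0^\dagger$ orthogonal to $f_0$. In particular $E_+\cong\varepsilon\oplus\varepsilon$ becomes trivial on a finite cover, so its Euler number is zero.

\begin{claim}\label{claim:push}
The map $f_0$ is equivariantly homotopic in $\Omega$ to a map $f_1$ with image in $\Omega\setminus C$.
\end{claim}
\begin{proof}
For $x\in\widetilde S$ and $\theta\in[0,\pi]$, let
\[
z_\theta(x)=\cos\theta\,f_0(x)+\sin\theta\,f_0^\dagger(x)\in Q .
\]
We have $z_0(x)\in C$ and $z_\pi(x)\notin\Omega$. The cone $C$ is closed and convex, while $\Omega$ is the intersection of $Q$ with an open convex cone. Hence
\[
\{\theta:z_\theta(x)\in C\}=[0,\theta_-(x)]\qquad\text{and}\qquad\{\theta:z_\theta(x)\in\Omega\}=[0,\theta_+(x)),
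\]
and $\theta_-(x)<\theta_+(x)$ by~\eqref{eq:hull}.

The condition $z_\theta(x)\in\Omega\setminus C$ thus defines an open subset of $S\times[0,\pi]$ whose fibers over $S$ are non-empty intervals. A partition of unity provides a continuous section $x\mapsto\theta(x)$. The maps $f_s(x)=z_{s\theta(x)}(x)$, for $s\in[0,1]$, form the required homotopy.
\end{proof}

By Claim~\ref{claim:push}, the class $\beta\in H_2(X,\Z/2)$ defined by $f_0$ has two disjoint representatives, so $\beta\cdot\beta=0$. On the other hand, Wu's formula gives
\[
\beta\cdot\beta=\big(w_2(X)+w_1(X)^2\big)(\beta).
\]
The formula is valid in the open manifold $X$, as one sees by doubling a compact submanifold of codimension zero that carries $\beta$.

The pullback of $TX$ to $S$ is the orthogonal complement of $f_0$ in $E\otimes\varepsilon$. It is isomorphic to the sum of the trivial line spanned by $f_0^\dagger$ and the bundle $E_-\otimes\varepsilon$. Recall that $E_-$ is orientable and that squares of degree-one classes vanish on $S$. We conclude that
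\[
0=w_2(E_-\otimes\varepsilon)+w_1(E_-\otimes\varepsilon)^2=w_2(E_-).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sp4}]
Suppose first that $\rho$ is as in Fact~\ref{fact:limit}(2a). The ordered pair of lines $(\xi(x^+),\xi(x^-))$ reduces the pullback of the flat $\PSp_4\R$-bundle over $T^1S$ to the subgroup
\[
(\R^\times\times\SL_2\R)/\{\pm I\}\cong\R_{>0}\times\SL_2\R .
\]
This subgroup lifts to $\Sp_4\R$. So the obstruction in $H^2(S,\Z/2)$ to lifting $\rho$ pulls back to zero, and it vanishes by Fact~\ref{fact:gysin}.

Suppose now that $\rho$ is as in Fact~\ref{fact:limit}(2b). If triples of limit points span subspaces of signature $(1,2)$, then $\rho$ lifts by Proposition~\ref{prop:ads}.

Otherwise, they span subspaces of signature $(2,1)$. Under the identification of isotropic lines in $\R^{2,3}$ with Lagrangians in $\R^4$, these are the triples of Maslov index $\pm2$. The sign is constant on positively oriented triples, so $\xi$ is monotone for one of the two orientations of $\partial\Gamma$. By Burger--Iozzi--Wienhard~\cite[Theorem~8]{BIW10}, a representation with a continuous, equivariant and monotone map to the Shilov boundary is maximal. Hence $\rho$ has Toledo number $\pm2\nu$.

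For the final count, recall from Section~\ref{sec:symplectic} that the types outside $N$ are indexed by their Toledo numbers, which are even integers. There are $2\nu-1=4g-5$ of them with $|\Tol|<2\nu$. Each is attained by some $P_e\oplus P_{e'}$, and we have just seen that none of them is Anosov. All the other types satisfying~\eqref{eq:MW} are Anosov by Theorem~\ref{thm:hermitian}.
\end{proof}

\end{document}
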